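# Nucleation and condensation in a lattice gas under Kawasaki dynamics at all subcritical temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study metastability for the Ising lattice gas under Kawasaki dynamics on a torus $\Lambda$ of dimension $d\ge2$. There is no reservoir, the temperature is fixed anywhere below the critical one, and the supersaturation $\varepsilon$ tends to zero. The system starts from the Gibbs measure restricted to subcritical configurations. Let $F\asymp\varepsilon^{1-d}$ be the free energy of the critical Wulff droplet, in units of the temperature. For $\varepsilon^{-d-1}\ll|\Lambda|\le e^{(1-\delta)F}$ we prove that nucleation occurs at time $e^{F+o(F)}/|\Lambda|$, that it is irreversible, and that the critical droplet has the Wulff shape. For $|\Lambda|\le e^{dF/(d+3)}$, the whole vapour loses a fixed fraction of its supersaturation on the same time scale. In infinite volume, the lifetime of the supersaturation lies between $e^{F/(d+1)-o(F)}$ and $e^{F+o(F)}$. The only deep equilibrium input is the surface-order large deviation principle. The results are unconditional for isotropic interactions and hold for any anisotropy given that principle.

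*AMS subject classifications.* 60K35; 82C20; 82C22; 82C26.

*Key words and phrases.* Lattice gas, Kawasaki dynamics, metastability, critical droplet, Wulff shape.

## 1 Introduction

A vapour brought slightly beyond saturation remains a vapour for a very long time. It condenses only after a fluctuation has produced a large enough droplet of liquid. A microscopic theory should answer three questions.

1. How long does it take to produce this droplet?
2. What is its shape?
3. Does condensation follow, and how long does the supersaturated state last?

The natural model is the lattice gas with Kawasaki dynamics, which conserves particles. The rigorous answers known to us concern the limit of zero temperature, where the vapour is almost ideal and the energy landscape can be analysed configuration by configuration. Here we fix any temperature below the critical one and let the supersaturation vanish, as in classical nucleation theory.

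Subsection 2.4 contains four main results. Theorem 2.1 identifies the exponential scale of the nucleation time in a closed system, and Theorem 2.2 identifies the gate as the Wulff shape. Theorem 2.3 shows that nucleation is followed by macroscopic depletion of the vapour, even in exponentially large volumes. Theorem 2.4 bounds the lifetime of the vapour uniformly in the volume.

### 1.1 Comparison with earlier results for Kawasaki dynamics

For a fixed box with open boundary and inverse temperature $\beta\to\infty$, nucleation was analysed in [HOS], and the prefactor was found in [BHN]. Weak anisotropy was treated in [NOS]. Our starting point is the work of Baldassarri and Nardi [BN] on strong anisotropy, where the critical droplet is not Wulff-shaped. Theorem 2.2 gives the opposite answer when $\varepsilon\to0$ at fixed $\beta$.

Closed systems of exponentially large volume were studied in [BHS] and [B+], for $d=2$ and $\beta\to\infty$. The closest result to ours is the nucleation theorem of [B+], which also starts from a restricted Gibbs measure. That paper singles out two remaining problems. One is to reach higher temperatures, where the obstacle is that Kawasaki dynamics is not monotone. The other is the stage in which the droplet becomes macroscopic and depletes the gas. We solve the first problem for the nucleation exponent and the gate. For the second, we find the exponential time scale of depletion in a range of exponentially large volumes.

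### 1.2 State of the art

At fixed temperature much more is known for Glauber dynamics. After the work of Schonmann [Sc], Schonmann and Shlosman [SS] expressed the planar relaxation time through the Wulff construction. See [GMV] for the exponential law and [BGW] for upper bounds in higher dimension. These works rely on monotonicity.

We use functional inequalities instead, built on three ideas.

- Two independent samples that are locally in the same phase can be exchanged across a surface at negligible cost. This transports probability between nearby droplet shapes.
- The isolated particles of the vapour form an exactly binomial reservoir. This converts estimates for creation and annihilation of particles into estimates for the conservative dynamics, with no mixing assumption.
- Every liquid region that contains a supercritical subset can be enlarged in small steps without increasing its free energy.

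The exchange uses the two-replica cluster representation of [CMR], also known as cluster swapping [Sh]. The choice of a cheap surface is in the spirit of the minimal sections of [Bo1]. Restricted ensembles go back to [PL], and our use of entropy dissipation follows [GPV].

We do not obtain prefactors, the exponential law, the tube of typical trajectories, or the exact exponent in infinite volume.

### 1.3 Outline of the paper

Section 2 defines the model and states the results. Section 3 states one static and one dynamical proposition and deduces Theorems 2.1, 2.2 and 2.4. Section 4 proves the two propositions. Section 5 treats supercritical growth and proves Theorem 2.3. The Appendix proves a geometric lemma.

## 2 Model and results

### 2.1 Definition of the model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $d\ge2$, and fix $U_1,\dots,U_d>0$. For $\eta\in\{0,1\}^\Lambda$ set
$$H(\eta)=-\sum_{i=1}^dU_i\sum_x\eta(x)\eta(x+e_i)+\Delta\sum_x\eta(x),\qquad \mu(\eta)\propto e^{-\beta H(\eta)}.$$
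The supersaturation is $\varepsilon=\sum_iU_i-\Delta$. We fix $\beta>\beta_c$. At $\varepsilon=0$, a gas of density $\rho_g<1/2$ coexists with a liquid of density $\rho_l=1-\rho_g$. Put
$$m^*=\rho_l-\rho_g,\qquad N=2\Big\lfloor\frac1{2\beta m^*\varepsilon}\Big\rfloor,\qquad S=N^{d-1}.$$
All limits are taken as $\varepsilon\downarrow0$. The side $L=L(\varepsilon)$ is a multiple of $N$, and we always assume
$$|\Lambda|/N^{d+1}\to\infty.\tag{2.1}$$
Whenever $\Theta$ appears, we assume that $S^{-1}\log|\Lambda|\to\Theta$. The coarse torus is $\mathbb T=(\mathbb Z/(L/N)\mathbb Z)^d$.

### 2.2 Kawasaki dynamics

Let $\eta^{xy}$ be $\eta$ with the occupations of $x$ and $y$ exchanged. For each pair of neighbours, the process $\eta_t$ jumps from $\eta$ to $\eta^{xy}$ at rate $e^{-\beta[H(\eta^{xy})-H(\eta)]_+}$. It is reversible for $\mu$. We write $\mathcal L$ for its generator and $\mathcal D(f)=-\mu(f\mathcal Lf)$. This form is comparable to $\sum_{x\sim y}\mu[(f(\eta^{xy})-f(\eta))^2]$.

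### 2.3 Definitions and notations

**1. Profiles.** Let $Q_M=[-M,M)^d$. For $A\subset\mathbb R^d$, let $A_N=\{x\in\mathbb Z^d:x/N\in A\}$. The profile of $\eta$ is
$$\varphi_\eta(y)=\frac{\eta(\lfloor Ny\rfloor)-\rho_g}{m^*}.$$
Its restriction to $Q_M$ belongs to the space $\mathcal K_M$ of measurable functions with values in $[-\rho_g/m^*,\rho_l/m^*]$. We use the norm $\|\varphi\|=\sup_A|\int_A\varphi|$, where $A$ ranges over axis-parallel boxes in $Q_M$. It induces the weak topology, so $\mathcal K_M$ is compact. Sets are identified with their indicators, up to null sets.

**2. Surface energy.** Let $\sigma$ be the surface tension, including the factor $\beta$. It extends to a norm on $\mathbb R^d$. For a set $u$ of finite perimeter, put
$$P(u)=\int_{\partial^*u}\sigma(n)\,d\mathcal H^{d-1},\qquad E_a(u)=P(u)-a|u|,\qquad E=E_1.$$
The Wulff shape is $W=\{y:y\cdot n\le\sigma(n)\text{ for all }n\}$. The function $E(rW)=(dr^{d-1}-r^d)|W|$ is maximal at $r=d-1$. The critical volume and the barrier are therefore
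$$v_c=(d-1)^d|W|,\qquad \Gamma=\frac{v_c}{d-1}.$$
The free energy in the abstract is $F=\Gamma S$.

**3. The equilibrium input.** Let $\omega$ be the Gibbs measure in $(Q_M)_N$ with $\varepsilon=0$ and empty boundary condition.

> **(W)** For every integer $M$, the profile under $\omega$ satisfies a large deviation principle in $\mathcal K_M$ with speed $S$. The rate function is $P(u)$ on sets $u\subset Q_M$ of finite perimeter, and $+\infty$ elsewhere.

For $U_1=\dots=U_d$, this is a theorem for every $\beta>\beta_c$. See [CP] together with [Bo2, Bo3] for $d\ge3$, and [Ce] together with [CM] for $d=2$. The usual formulation, in $L^1$ for local averages, implies this one.

For unequal couplings, see [BIV, Bo2, Bo3] for extensions of the underlying theory to finite-range ferromagnets. We know no reference that states (W) in exactly this form in that case. **For unequal couplings, (W) is therefore a hypothesis of our theorems.**

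**4. The metastable state.** The mass of a cube $c$ is
$$m_\eta(c)=\frac1{m^*N^d}\Big[\sum_{x\in c_N}(\eta(x)-\rho_g)\Big]_+.$$
Fix an integer $M_0$, large enough that Lemma 3.2 holds and $M_0^d\ge2v_c$. The *windows* are $V_x=x+[0,M_0)^d$ for $x\in\mathbb T$. The mass of a window is the sum of the masses of its unit cubes. Define
$$\mathcal R=\{\eta:\text{every window has mass}<v_c\},\qquad \mu_{\mathcal R}=\mu(\cdot\mid\mathcal R).$$
We write $\mathbb P$ for the law of the dynamics started from $\mu_{\mathcal R}$, and $\tau$ for its exit time from $\mathcal R$.

**5. Measured supersaturation.** A *test site* is a site with even coordinates all of whose neighbours are empty. If a box $B$ contains $k_1$ occupied and $k_0$ empty test sites, put
$$\varepsilon_B(\eta)=\sum_iU_i+\beta^{-1}\log(k_1/k_0),$$
with $\varepsilon_B=0$ if $k_0k_1=0$. Under $\mu$, a test site is occupied with odds $e^{-\beta\Delta}$. Thus $\varepsilon_B$ reads the supersaturation off the density of free particles. Let $B_x$ be the cube of side $\min(L,2N^2)$ centred at $Nx$.

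### 2.4 Main results

In all four theorems, $\delta>0$ is arbitrary.

**Theorem 2.1 (Nucleation time).** If $0\le\Theta<\Gamma$, then
$$\mathbb P\big(e^{(\Gamma-\Theta-\delta)S}\le\tau\le e^{(\Gamma-\Theta+\delta)S}\big)\to1.$$
Moreover,
$$\sup_{t\ge e^{(\Gamma-\Theta+\delta)S}}\mathbb P(\eta_t\in\mathcal R)\to0.\tag{2.2}$$

In words, the nucleation rate per unit volume is $e^{-\Gamma S+o(S)}$, and at later times the system is no longer found in the metastable set.

**Theorem 2.2 (Gate).** Let $0\le\Theta<\Gamma$. With probability tending to one, the following holds for every window $V_x$ that has mass at least $v_c$ at time $\tau$. The profile $\varphi_{\eta_\tau}(x+\cdot)$ is within distance $\delta$, in $\mathcal K_{M_0}$, of a translate of $(d-1)W$ contained in $\overline{V_0}$.

**Theorem 2.3 (Depletion of the vapour).** There is $\gamma_0>0$, depending only on $\sigma$ and $d$, such that the following holds for $0\le\Theta\le d\Gamma/(d+3)$.

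(i) If $t\le e^{(\Gamma-\Theta-\delta)S}$, then $\varepsilon_\Lambda(\eta_t)/\varepsilon\to1$ in probability.

(ii) If $T\ge e^{(\Gamma-\Theta+\delta)S}$, then
$$\frac1T\int_0^T\mathbb P\big(\varepsilon_\Lambda(\eta_t)\ge(1-\gamma_0)\varepsilon\big)\,dt\to0.$$

**Theorem 2.4 (Arbitrary volume).** Assume (2.1), with no upper bound on $L$.

(i) If $t\le e^{(\Gamma/(d+1)-\delta)S}$, then $\varepsilon_{B_0}(\eta_t)/\varepsilon\to1$ in probability.

(ii) If $a\in(0,1]$ and $T\ge e^{(\Gamma a^{1-d}+\delta)S}$, then
$$\frac1T\int_0^T\mathbb P\big(\varepsilon_{B_0}(\eta_t)\ge a\varepsilon\big)\,dt\to0.$$

Both statements also hold on $\mathbb Z^d$, starting from any weak limit point of $\mu_{\mathcal R}$ as $L\to\infty$.

### 2.5 Heuristic discussion

Nothing in this subsection is used in the proofs.

The vapour holds an excess of order $|\Lambda|/N$ particles, and a critical droplet needs order $N^d$ of them. Condition (2.1) says that the excess is much larger than this need. The same scale governs equilibrium droplet formation [BCK].

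For $d=2$ and large $\beta$, the barrier $\Gamma S$ is close to $\beta U_1U_2/\varepsilon$, the leading term of the barrier in [BN]. At zero temperature all rectangles of height $U_2/\varepsilon$ have the same energy, so microscopic moves select the critical one. At positive temperature the droplet boundary can advance in small pieces, and the variational problem selects the shape.

In infinite volume we expect the exponent $\Gamma/(d+1)$ to be correct. Diffusion-limited growth is unstable and should produce branches that advance at constant speed. We cannot prove this.

## 3 Model-dependent results

### 3.1 Notation and standard facts

Constants $c,C$ never depend on $\varepsilon$ or $L$. A quantity is *negligible* if it is $O(e^{-AS})$ for every $A$. We write $\eta\approx u$ for $\|\varphi_\eta-u\|\le\kappa_N$, where $\kappa_N\to0$ is a deterministic sequence that may be enlarged finitely many times.

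Let $\omega^0$ be the Gibbs measure in $(Q_M)_N$ at $\varepsilon=0$ with an arbitrary boundary condition. For $a=O(N)$, let
$$\omega^a\propto e^{aS\int_{Q_M}\varphi_\eta}\,\omega^0.$$
The conditional laws of $\mu$ have this form, with $a=\beta m^*\varepsilon N\to1$. All estimates are uniform in the boundary condition. With $\eta^x$ denoting $\eta$ flipped at $x$, put
$$\mathcal G(g)=\sum_x\omega^a\big[(1-\eta(x))(g(\eta^x)-g(\eta))^2\big].$$

**(F1)** Single-site conditional probabilities are bounded away from $0$ and $1$. In a box of side $O(N)$, changing the boundary condition, or changing $a$ within a bounded interval, alters probabilities by a factor at most $e^{CS}$.

**(F2)** For a box $A$, bounded $a$ and $\kappa>0$, the density in $A_N$ lies outside $[\rho_g-\kappa,\rho_l+\kappa]$ with probability at most $e^{-cN^d}$. This is the Chernoff bound, since $\rho_g$ and $\rho_l$ are the one-sided derivatives of the pressure.

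**(F3)** For a box $A$ and bounded $a$, given the outside of $A_N$, the density in $A_N$ is at most $\rho_g$ with probability at least $e^{-CS}$. The same bound holds for density at least $\rho_l$.

To see this, take $a=0$ and empty boundary condition. The mean density is at most $\rho_g$ by FKG. Markov's inequality and the removal of one particle give a polynomial lower bound. Now use (F1) and particle-hole symmetry. We call the first event *clearing* $A$. Clearing every unit cube gives
$$\log(1/\mu(\mathcal R))\le CS|\mathbb T|=C|\Lambda|/N.\tag{3.1}$$

**(F4)** In a box with sides at most $\ell$ and any boundary condition, $\operatorname{Var}(g)\le e^{C\ell^{d-1}}\mathcal G(g)$. See [Sc, Mar].

**(F5)** The moving particle lemma ([SY]; see also [BBD, Lemma 4.1]) holds at every temperature. If $\pi$ is a shortest path from $x$ to $y$ that takes the coordinate directions in order, then
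$$\mu[(f(\eta^{xy})-f(\eta))^2]\le C|\pi|\sum_{\{z,z'\}\in\pi}\mu[(f(\eta^{zz'})-f(\eta))^2].$$

**(F6)** The following properties of $P$ are classical [Mag, FM].

- It is lower semicontinuous in $L^1$, and its sublevel sets in a bounded domain are compact.
- It is submodular: $P(u\cup w)+P(u\cap w)\le P(u)+P(w)$.
- It controls translations: $|u\setminus(u+y)|\le C|y|P(u)$.
- The Wulff inequality holds, with equality only for translates of dilates of $W$:
$$P(u)\ge\tfrac d{d-1}\,v_c^{1/d}|u|^{1-1/d}.$$

In particular, $E(u)\ge|u|/(d-1)$ whenever $|u|\le v_c$.

### 3.2 Restricted ensembles

Fix an integer $q$ and call the cubes $q^{-1}(j+[0,1)^d)$, $j\in\mathbb Z^d$, *cells*. A *constraint list* is a finite list $(A_j,v_j)$, where $A_j$ is a finite union of cells and $v_j>0$. It defines the set
$$\mathcal C=\Big\{\eta:\sum_{c\subset x+A_j}m_\eta(c)<v_j\text{ for all }x\in\mathbb T\text{ and all }j\Big\},$$
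where the sum runs over cells. Clearing a cell preserves $\mathcal C$. A bounded set $u$ of finite perimeter is *admissible* if $|u\cap(x+A_j)|\le v_j$ for all $x\in\mathbb Z^d$ and all $j$. The set $\mathcal R$ corresponds to $q=1$ and the single constraint $(V_0,v_c)$.

**Proposition 3.1.** Suppose that for some $c>0$ every admissible set satisfies $E(u)\ge c|u|$. Let $\mathcal F\subset\mathcal K_{M'}$ be closed, and let $\kappa_N\to0$. Then, however fast $L$ grows,
$$\limsup S^{-1}\log\mu\big(\operatorname{dist}(\varphi_\eta,\mathcal F)\le\kappa_N\mid\mathcal C\big)\le-I,$$
where $I=\inf\{E(u):u\text{ admissible},\ u\cap Q_{M'}\in\mathcal F\}$.

**Lemma 3.2.** If $M_0$ is large, every set admissible for $\mathcal R$ satisfies $E(u)\ge|u|/(d-1)$.

The proofs are in Subsection 4.2 and the Appendix. Together they give, for $0<v\le v_c$,
$$\mu_{\mathcal R}\big(V_0\text{ has mass}\ge v-o(1)\big)\le e^{-(v/(d-1)-o(1))S}.\tag{3.2}$$

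### 3.3 Reference chains and the main inequality

**Definition 3.3.** A *chain* in $Q_M$ is a sequence $u_0\subset\dots\subset u_n\subset Q_M$ of sets of finite perimeter, with $u_n\setminus u_0\subset Q_{M-2}$, such that for each $i$
$$|u_i\setminus u_{i-1}|\le\tfrac1M,\qquad P(w)\ge P(u_i)-\tfrac1M\quad\text{whenever }u_{i-1}\subset w\subset u_i.\tag{3.3}$$
It is an *$(a,b)$-chain* if in addition
$$\max_iE_a(u_i)\le E_a(u_0)+b,\qquad E_a(u_n)\le E_a(u_0)-3\Gamma.$$

An $(a,b)$-chain is also an $(\alpha,b)$-chain for every $\alpha\ge a$.

Call a box $B$ *regular* if $k_0,k_1\ge c_0|B|$. By (F1) we can fix $c_0>0$ so that regularity fails with probability at most $e^{-c|B|}$ under $\mu$, for any configuration outside $B$.

**Proposition 3.4.** For every $\delta>0$ there is $M(\delta)$ with the following property. Let $M\ge M(\delta)$, $0<a<a'$ and $b\ge0$. Let $\mathcal F\subset\mathcal K_M$ be closed, and suppose that

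- every $\varphi\in\mathcal F$ has average less than $1$ on some box;
- an $(a,b)$-chain starts from every set of finite perimeter in $\mathcal F$.

Then there is an open set $\mathcal U\supset\mathcal F$ such that, for small $\varepsilon$ and all $f$,
$$\sum_{x\in\mathbb T}\mu\Big(f^2\,\mathbf 1\{\varphi_\eta(x+\cdot)\in\mathcal U,\ B_x\text{ regular},\ \varepsilon_{B_x}\ge a'\varepsilon\}\Big)\le\ell^2e^{(b+\delta)S}\mathcal D(f)+|\mathbb T|e^{-2\Gamma S}\mu(f^2).\tag{3.4}$$
Here $\ell$ is the side of $B_x$. The same holds with every $B_x$ replaced by $\Lambda$ and $\ell=L$.

The proof is in Subsection 4.3.

The basic example is $\mathcal F_0=\{\int_{Q_M}\varphi\le0\}$, whose only set is the empty one. For $M$ large, closely spaced dilates $r_iW$ form an $(a,\Gamma a^{1-d})$-chain from $\emptyset$. Indeed, (3.3) follows from the Wulff inequality, and $\max_rE_a(rW)=\Gamma a^{1-d}$. By compactness, the resulting $\mathcal U$ contains $\{\int_{Q_M}\varphi\le\kappa\}$ for some $\kappa>0$.

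**Lemma 3.5.** Let $B$ be $B_0$ or $\Lambda$, and fix $M$ and $\kappa>0$.

(i) Uniformly in $t$, with probability tending to one, $B$ is regular for $\eta_t$ and $\int_{Q_M}\varphi_{\eta_t}\le\kappa$.

(ii) Under $\mu_{\mathcal R}$, $\varepsilon_B/\varepsilon\to1$ in probability. For $B=\Lambda$ we assume $\Theta<\Gamma$.

**Proof.** (i) Let $\mathcal A$ be an event that depends on a cube of volume $V\ge N^d$ and has $\mu$-probability at most $e^{-cV}$ given the outside. Take $n\ge c|\Lambda|/V$ disjoint translates of the cube by vectors in $N\mathbb Z^d$, and let $X$ count the translates of $\mathcal A$ that occur. Then $\mu(e^{cVX})\le2^n$.

The law of $\eta_t$ is invariant under these translations. Its entropy relative to $\mu$ decreases in time, so it is at most $C|\Lambda|/N$ by (3.1). The entropy inequality gives $\mathbb P(\eta_t\in\mathcal A)\le C/N$.

This proves regularity. With (F2), it also shows that the negative part of $\int_{Q_M}\varphi_{\eta_t}$ tends to zero in mean. By conservation of particles, the mean of this integral does not depend on $t$. It is at most $o(1)$ by (3.2). Hence the positive part also tends to zero in mean.

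(ii) Let $z=e^{-\beta\Delta}$ and $Y=k_1-zk_0$. Removing a particle from a test site preserves $\mathcal R$ and the set of test sites. Adding one preserves $\mathcal R$ unless a window meeting $B$ has mass $v_c-o(1)$. By (3.2), that event has probability $p\le e^{-cS}$. Changing variables at each test site gives
$$\mu_{\mathcal R}(k_1Y)=z\,\mu_{\mathcal R}\big(k_0(Y+1+z)\big)+O(p|B|^2).$$
Thus $\mu_{\mathcal R}(Y^2)\le C|B|+Cp|B|^2=o(|B|^2/N^2)$. With regularity, this yields $k_1/k_0=z(1+o(1/N))$ in probability. ∎

### 3.4 Proof of Theorems 2.1, 2.2 and 2.4

Let $\bar\eta_t$ be the dynamics in which exchanges leading out of $\mathcal R$ are suppressed. It is stationary under $\mu_{\mathcal R}$. Construct it with the same initial state, Poisson clocks and acceptance variables as $\eta_t$, so that the two agree before $\tau$.

Only $CN^d$ bonds affect a given window, and an exchange changes its mass by $o(1)$. By (3.2), the expected number of exchanges suppressed before time $t$ on account of a given window is at most
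$$t\,e^{-(\Gamma-o(1))S}.\tag{3.5}$$

**Proof of Theorem 2.1.** Summing (3.5) over the windows gives the lower bound on $\tau$. It remains to prove (2.2), which implies the upper bound.

Put $f_t=e^{t\mathcal L}\mathbf 1_{\mathcal R}$. The spectral theorem gives $\mu(f_t^2)\le\mu(\mathcal R)$ and $\mathcal D(f_t)\le\mu(\mathcal R)/t$. Apply (3.4) to $f_t$ and $\mathcal F_0$, with $a<a'<1$ close to $1$ and with $\delta/4$ in place of $\delta$. By Lemma 3.5, each indicator in (3.4) equals one with $\mu_{\mathcal R}$-probability $1-o(1)$. Dividing by $|\mathbb T|\mu(\mathcal R)$ and using $0\le f_t\le1$, we get
$$\mathbb P(\eta_t\in\mathcal R)^2\le\mu_{\mathcal R}(f_t^2)\le t^{-1}e^{(\Gamma-\Theta+\delta/2)S}+o(1),$$
uniformly in $t$. ∎

**Proof of Theorem 2.2.** Let $\mathcal F$ be the closed set of profiles for which $V_0$ has mass at least $v_c$ and whose distance from the translates in the statement is at least $\delta$. We claim that its rate $I$ in Proposition 3.1 exceeds $\Gamma$.

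Otherwise there are admissible sets $u_k$ with $u_k\cap Q_{M_0}\in\mathcal F$ and $E(u_k)\le\Gamma+o(1)$. By Lemma 3.2,
$$v_c\le|u_k\cap V_0|\le|u_k|\le v_c+o(1).$$
A subsequence converges in $L^1$ to a set $u\subset V_0$ with $|u|=v_c$ and $E(u)\le\Gamma$. By (F6), $u$ is a translate of $(d-1)W$. This contradicts $u\in\mathcal F$.

Take $I'\in(\Gamma,I)$. As in (3.5), the conclusion fails with probability at most $\mathbb P(\tau>t)+t|\Lambda|e^{-I'S}$. Choose $t=e^{((\Gamma+I')/2-\Theta)S}$ and use Theorem 2.1. ∎

**Proof of Theorem 2.4.** (i) A discrepancy between $\eta_t$ and $\bar\eta_t$ can be traced back to a suppressed exchange through a time-ordered sequence of clock rings, each within bounded distance of the previous one. The expected number of such sequences of length $n$ ending near $B_0$ is at most $C|B_0|(Ct)^n/n!$. So, with probability tending to one, only suppressions within distance $C(t+N^2)$ can affect $\varepsilon_{B_0}$. By (3.5), their expected number is at most
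$$C(t+N^2)^d\,t\,e^{-(\Gamma-o(1))S}\to0.$$
Now apply Lemma 3.5(ii) to $\bar\eta_t$.

(ii) Let $p_t$ be the density of the law of $\eta_t$ with respect to $\mu$. Entropy dissipation and (3.1) give $\int_0^\infty\mathcal D(\sqrt{p_t})\,dt\le CS|\mathbb T|$. Apply (3.4) to $\sqrt{p_t}$ and $\mathcal F_0$, with threshold $a'=a$, chains for a slightly smaller parameter, and $\delta/4$. Translation invariance and Lemma 3.5(i) bound the time average in the statement by
$$T^{-1}e^{(\Gamma a^{1-d}+\delta/2)S}+o(1).$$

Both statements hold for every choice of $L(\varepsilon)$, hence uniformly in large $L$. At fixed $\varepsilon$ and $t$, probabilities of local events converge along any sequence $L\to\infty$ on which the initial laws converge. This gives the statements on $\mathbb Z^d$. ∎

## 4 Proof of the main propositions

### 4.1 Useful lemmas

Sample $(\eta,\xi)$ from $\omega^0\otimes\omega$. Call a bond $\{x,y\}$ of $(Q_M)_N$ *eligible* if $\eta(x)=\eta(y)\ne\xi(x)=\xi(y)$. Independently, open each eligible bond in direction $i$ with probability $1-e^{-\beta U_i}$. This splits $\{\eta\ne\xi\}$ into clusters. A cluster is *big* if it has more than $\sqrt N$ sites, and *small* otherwise. Let $\mathfrak B$ be the union of the big clusters.

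For $Y\subset(Q_{M-1})_N$, let $(\eta^Y,\xi^Y)$ be obtained by exchanging $\eta$ and $\xi$ on $Y\cap\mathfrak B$ and on all small clusters contained in $Y$. Nothing changes outside $Y$. Inside $Y$, the two configurations are fully exchanged except within distance $\sqrt N$ of the boundary. Let $\partial Y$ be the set of bonds leaving $Y$, and let $n(Y)$ be the number of these that touch $\mathfrak B$.

**Lemma 4.1 (Exchange).**

(i) For fixed $Y$ and $s,t>0$, the law of $(\eta^Y,\xi^Y)$ on the event $\{n(Y)\le sS\}$ is at most
$$\exp\big(tsS+Ce^{-t}|\partial Y|\big)\;\omega^0\otimes\omega.$$

(ii) Let $u,u'\subset Q_M$ be measurable, and let $\Omega\subset Q_M$ be a finite union of boxes. Outside an event of negligible probability, $\eta\approx u$ and $\xi\approx u'$ imply
$$|\mathfrak B\cap\Omega_N|\le\big(|(u\triangle u')\cap\Omega|+o(1)\big)N^d.$$

**Lemma 4.2 (Very unlikely sets are not traps).** For all $\delta>0$ and $M$ there is $A$ such that, for every $a=O(N)$, every event $\mathcal X$ and every $g$,
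$$\omega^a(g^2\mathbf 1_{\mathcal X})\le e^{\delta S/4}\mathcal G(g)+e^{AS}\omega^a(\mathcal X)\,\omega^a(g^2).$$

Both lemmas are proved in Subsection 4.4.

### 4.2 Proof of Proposition 3.1

We move the liquid near the origin into an auxiliary box with empty boundary condition, where (W) gives its cost. Let $D$ be an integer larger than the diameters of all the $A_j$, and take $M$ much larger than $D$ and $M'$. In this proof, constants $C$ do not depend on $M$.

**Step 1: fixing the profile.** Pass to a subsequence realizing the limsup, which we may assume finite. By compactness of $\mathcal K_M$, there is a profile $u$ such that, along a further subsequence, intersecting our event with $\{\eta\approx u\}$ does not change its exponential rate. Call the intersection $\mathcal A\subset\mathcal C$. The restriction of $u$ to $Q_{M'}$ lies in $\mathcal F$.

Let $\mathcal C^\circ$ be the set of configurations that agree outside $(Q_M)_N$ with an element of $\mathcal C$. Clearing all cells of $Q_M$ shows that $\mu(\mathcal C^\circ)\le e^{C_MS}\mu(\mathcal C)$. We may therefore condition on the outside and discard events of negligible conditional probability. In particular, (W) and (F1) force $u$ to be a set of finite perimeter. Since $\mathcal A\subset\mathcal C$, every subset of $u\cap Q_{M-D}$ of finite perimeter is admissible.

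**Step 2: a shell with little liquid.** The increasing function $r\mapsto1+|u\cap Q_r|$ is at most $1+(2M)^d$. By pigeonhole, there is an integer $r\in[M/2,3M/4]$ with
$$s:=|u\cap(Q_{r+D+1}\setminus Q_r)|\le C\,\frac{\log M}M\,(1+|u\cap Q_r|).\tag{4.1}$$

**Step 3: exchange.** Sample $\xi$ from $\omega$. With probability tending to one, $\xi\approx\emptyset$. By Lemma 4.1(ii) and averaging, one of the $N$ concentric lattice cubes $Y$ between $(Q_r)_N$ and $(Q_{r+1})_N$ has $n(Y)\le C(s+o(1))S$.

Apply Lemma 4.1(i) with $t=d\log M$, and sum over the choices of $Y$. The exchange costs a factor at most
$$\exp\big\{S\big(Cs\log M+C/M+o(1)\big)\big\}.$$
Passing from $\omega^0$ to the conditional law of $\mu$ costs a further factor $\exp\{S(|u\cap Q_{r+1}|+o(1))\}$, which accounts for the particles removed from $\eta$.

The profile of $\xi^Y$ is within $o(1)$ of the closed set
$$\mathcal S=\{\varphi:\mathbf 1_{u\cap Q_r}\le\varphi\le\mathbf 1_{u\cap Q_{r+1}}\}.$$
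By (W), such configurations have total $\omega$-weight at most $\exp\{-S(\inf_{w\in\mathcal S}P(w)-o(1))\}$.

**Step 4: restoring the constraints.** Choose $c'>0$ so that, for every $j$, $c'$ times the number of cells of $A_j$ is at most $v_j/2$. Call a cell of $Q_{r+D+1}\setminus Q_r$ *dirty* if $u$ occupies volume at least $c'$ in it. There are at most $Cs$ dirty cells.

Clearing the dirty cells brings $\eta^Y$ into $\mathcal C$. Indeed, a constraint whose support meets $Y$ then has mass at most $v_j/2+o(1)$, and the masses of all other constraints have not increased. By (F3), the possible configurations $\eta^Y$ have total $\mu$-weight at most $e^{CsS}\mu(\mathcal C)$.

Combining the steps,
$$\limsup S^{-1}\log\mu(\mathcal A\mid\mathcal C)\le-\inf_{w\in\mathcal S}E(w)+Cs\log M+C/M.$$
Every set $w\in\mathcal S$ of finite perimeter is admissible and agrees with $u$ on $Q_{M'}$. Hence $E(w)\ge J:=\max(I,c|u\cap Q_r|)$. By (4.1), the right-hand side is at most
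$$-J+C(1+J)\frac{(\log M)^2}M.$$
Since $J\ge I$, letting $M\to\infty$ finishes the proof. ∎

### 4.3 Proof of Proposition 3.4

We first prove an inequality for creation and annihilation in one box. We claim that every $\varphi_0\in\mathcal F$ has a neighbourhood $\mathcal U_0$ such that
$$\omega^\alpha(g^2\mathbf 1_{\mathcal U_0})\le e^{(b+3\delta/4)S}\mathcal G(g)+e^{-5\Gamma S/2}\omega^\alpha(g^2)\tag{4.2}$$
for small $\varepsilon$, all $\alpha\in[a,CN]$ and all $g$.

It suffices to prove (4.2) for $\mathcal U_0=\{\eta\approx\varphi_0\}$ with an arbitrary sequence $\kappa_N\to0$. If no fixed neighbourhood worked, a diagonal argument would produce such a sequence along which (4.2) fails.

**Step 1: unlikely profiles.** There are a box $A'$ and $\kappa>0$ with $\int_{A'}\varphi_0\le|A'|-2\kappa$. Condition on the outside of $A'_N$, and compare $\mathcal U_0$ with the event that the density in $A'_N$ is at least $\rho_l$. By (F3),
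$$\omega^\alpha(\mathcal U_0)\le e^{(C-\alpha\kappa)S}.$$
Lemma 4.2 then gives (4.2) for all $\alpha$ above some constant.

Assume from now on that $\alpha$ is bounded. If $\varphi_0$ is not a set of finite perimeter, $\omega^\alpha(\mathcal U_0)$ is negligible by (W) and (F1), and Lemma 4.2 applies again. So we may assume that $\varphi_0=u_0$ starts an $(a,b)$-chain $u_0,\dots,u_n$.

**Step 2: following the chain.** Choose $\theta=\theta(\delta)\in(0,1/4)$ so that the constant in (F4) for side $2\theta N$ is at most $e^{\delta S/4}$. Start from $\omega^0$ restricted to $\mathcal U_0$, without normalizing. We construct a random sequence of configurations in $n$ stages, discarding negligible mass at each stage. After stage $i$, the current configuration will satisfy $\eta\approx u_i$, and its law will be at most
$$e^{(P(u_i)-P(u_0)+o(1))S}\,\omega^0.\tag{4.3}$$

At stage $i$, sample $\xi$ independently from $\omega(\cdot\mid\xi\approx u_i)$. If the tolerance decreases slowly enough, (W) shows that the conditioning event has probability at least $e^{-(P(u_i)+o(1))S}$. The law of $(\eta,\xi)$ is thus at most $e^{O(S)}\omega^0\otimes\omega$, so we can discard the exceptional events of Lemma 4.1(ii).

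The sets $u_{i-1}$ and $u_i$ agree outside $Q_{M-2}$. Hence some lattice cube $Y$ between $(Q_{M-2})_N$ and $(Q_{M-1})_N$ has $n(Y)=o(S)$. The stage ends at $\eta^Y$. We have $\eta^Y\approx u_i$ and $\xi^Y\approx u_{i-1}$. By Lemma 4.1(i), with $t\to\infty$ slowly, the exchange costs $e^{o(S)}$. Summing over $\xi^Y$ gains a factor $e^{-(P(u_{i-1})-o(1))S}$ by (W). This proves (4.3).

We now interpolate between $\eta$ and $\eta^Y$. Lemma 4.1(ii) also gives $|\mathfrak B|\le2N^d/M$. Partition the lattice into cubes of side $\lfloor\theta N\rfloor$. For a suitable shift of the partition, at most $CS/(\theta M)$ bonds between different cubes touch $\mathfrak B$. Enumerate the cubes meeting $Y$, and let $Y_j$ be the part of $Y$ covered by the first $j$ of them. Then
$$n(Y_j)\le\frac{CS}{\theta M},\qquad|\partial Y_j|\le\frac{CM^dS}\theta,$$
with $C$ independent of $M$. Consecutive configurations $\eta^{Y_j}$ differ only in a cube of side $2\theta N$.

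By Lemma 4.1(i) with $t=(d+1)\log M$, each partial exchange costs at most $\exp\{CS\log M/(\theta M)\}$. There are only polynomially many choices of $Y$ and of the shift. The profile of $\xi^{Y_j}$ is within $o(1)$ of $\{\mathbf 1_{u_{i-1}}\le\varphi\le\mathbf 1_{u_i}\}$. By (W) and (3.3), summing over $\xi^{Y_j}$ gains a factor $e^{-(P(u_i)-1/M-o(1))S}$. So, for $M\ge M(\delta)$, the law of each $\eta^{Y_j}$ is at most
$$e^{(P(u_{i-1})-P(u_0)+\delta/4)S}\,\omega^0.\tag{4.4}$$
The profile of $\eta^{Y_j}$ has integral at least $|u_{i-1}|-o(1)$.

**Step 3: the local inequality.** Concatenate the stages into a sequence $\zeta_0,\dots,\zeta_J$. Repeating terms if necessary, we take $J$ deterministic and independent of $N$. Weight the law of the sequence by $(d\omega^\alpha/d\omega^0)(\zeta_0)$, and write $\mathbf E$ for integration against the result. By (4.3), (4.4) and Definition 3.3,
$$\operatorname{law}(\zeta_j)\le e^{(b+\delta/4+o(1))S}\omega^\alpha,\qquad\operatorname{law}(\zeta_J)\le e^{-(3\Gamma-o(1))S}\omega^\alpha.\tag{4.5}$$

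Let $\mathcal X\subset\mathcal U_0$ be the set of starting points that lose more than half of their mass to the discarded events. Its $\omega^\alpha$-measure is negligible, so Lemma 4.2 controls $\omega^\alpha(g^2\mathbf 1_{\mathcal X})$. For the remaining points,
$$\omega^\alpha(g^2\mathbf 1_{\mathcal U_0\setminus\mathcal X})\le4\,\mathbf E[g(\zeta_J)^2]+4J\sum_{j=1}^J\mathbf E\big[(g(\zeta_j)-g(\zeta_{j-1}))^2\big].$$

For a lattice cube $Z$, let $g_Z$ be $g$ minus its conditional mean given the outside of $Z$. If $\zeta_{j-1}$ and $\zeta_j$ agree outside $Z$, the increment of $g$ equals that of $g_Z$. By (F4), $\omega^\alpha(g_Z^2)\le e^{\delta S/4}\mathcal G(g)$ for the cubes that occur. Sum over the polynomially many such cubes and use (4.5). This proves (4.2).

Finitely many neighbourhoods $\mathcal U_0$ cover $\mathcal F$. Let $\mathcal U$ be their union.

**Step 4: the vapour as a reservoir.** Fix $x\in\mathbb T$, put $Q=(x+Q_M)_N$, and let $B$ be $B_x$ or $\Lambda$. Let $\Sigma$ be the set of test sites of $B$ at distance at least $2$ from $Q$. It is determined by the sites outside $Q\cup(2\mathbb Z)^d$.

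Condition on $\Sigma$, on the configuration outside $Q\cup\Sigma$, and on the number $k$ of particles in $Q\cup\Sigma$. Put $n=|\Sigma|$. Only conditionings compatible with regularity of $B$ and with $\varepsilon_B\ge a'\varepsilon$ matter. For these, $k$ and $n-k$ are at least $c|B|$, and by (2.1),
$$\alpha:=m^*N\Big(\beta\sum_iU_i+\log\frac k{n-k}\Big)=\beta m^*N\varepsilon_B+O\Big(\frac{N^{d+1}}{|B|}\Big)\in[a,CN].$$

Particles on $\Sigma$ have no interaction. Given the configuration $\zeta$ in $Q$, they therefore occupy a uniform subset of $\Sigma$ of size $k-|\zeta|$. For $j\le|Q|$,
$$\binom n{k-j}\Big/\binom nk=\Big(\frac k{n-k}\Big)^je^{O(|Q|^2/|B|)},$$
and $|Q|^2/|B|=o(S)$ by (2.1). The conditional law of $\zeta$ is thus within a factor $e^{o(S)}$ of $\omega^\alpha$. Up to such factors, (4.2) holds for this law and for $\mathcal U$.

Apply it to $g(\zeta)$, defined as the square root of the conditional mean of $f^2$ given $\zeta$. If $\zeta(z)=0$, couple the conditional laws given $\zeta$ and $\zeta^z$ by moving a uniformly chosen particle of $\Sigma$ to $z$. The triangle inequality in $L^2$ gives
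$$(g(\zeta^z)-g(\zeta))^2\le\frac C{|B|}\sum_{y\in B}\mu\big[(f(\eta^{zy})-f(\eta))^2\mid\zeta\text{ and the conditioning}\big].$$

Average over the conditioning and sum over $x$. The pairs $(z,y)$ that occur have $|z-y|_\infty\le\ell$, and each occurs a bounded number of times. A given bond lies on at most $C\ell^{d+1}$ of the corresponding paths. By (F5),
$$\ell^{-d}\sum_{|z-y|_\infty\le\ell}\mu[(f(\eta^{zy})-f(\eta))^2]\le C\ell^2\mathcal D(f).$$
This proves (3.4). ∎

### 4.4 Proof of the lemmas

**Proof of Lemma 4.1.** A bond $\{x,y\}$ in direction $i$ contributes the factor $e^{\beta U_i(\eta(x)\eta(y)+\xi(x)\xi(y))}$ to the weight of $(\eta,\xi)$. This factor equals a function of $\eta+\xi$, multiplied by $1+(e^{\beta U_i}-1)\mathbf 1\{\text{the bond is eligible}\}$.

Let $o$ be the set of open bonds. The weight of a triple $(\eta,\xi,o)$ vanishes unless all bonds of $o$ are eligible. Otherwise it is the product of three terms: a function of $\eta+\xi$, the boundary term of $\eta$, and a factor $e^{\beta U_i}-1$ for each open bond.

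(i) The exchange preserves $\eta+\xi$ and the boundary term. The pair $(\eta,\xi)$ can be recovered from $(\eta^Y,\xi^Y,o)$, because the clusters depend only on $\eta+\xi$ and $o$. All bonds of $o$ remain eligible after the exchange, except for at most $sS$ bonds of $\partial Y$.

Fix the image pair and sum over $o$. The sum over the eligible part of $o$ is at most the weight of the image pair under $\omega^0\otimes\omega$. The remaining bonds contribute at most
$$\sum_{o'\subset\partial Y,\ |o'|\le sS}C^{|o'|}\le e^{tsS}(1+Ce^{-t})^{|\partial Y|}.$$

(ii) Let $\eta^+$ and $\eta^-$ be $\eta$ with $\mathfrak B$ filled and emptied, respectively. Define $\xi^\pm$ in the same way. Each of these four configurations arises by exchanging some big clusters. Such an exchange alters the weight only through the boundary term, by a factor at most $e^{CS}$. There are at most $CN^{d-1/2}$ big clusters. Hence each of the four laws is at most $e^{o(N^d)}$ times the corresponding original law, and (F2) applies to all four.

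Fix $\kappa>0$, and partition $\Omega$ into small boxes. In any box $c$, the numbers of particles satisfy
$$|\eta^\pm|_c+|\xi^\pm|_c=|\eta|_c+|\xi|_c\pm|\mathfrak B\cap c_N|.$$
Suppose that $u$ and $u'$ both fill at least a fraction $1-\kappa$ of $c$. Then $\eta$ and $\xi$ have density at least $\rho_l-2\kappa$ there. Outside an event of probability $e^{-c(\kappa)N^d}$, both $\eta^+$ and $\xi^+$ have density at most $\rho_l+\kappa$. So $\mathfrak B$ has density at most $6\kappa$ in $c$. If $u$ and $u'$ both fill at most a fraction $\kappa$ of $c$, the same follows using $\eta^-$ and $\xi^-$.

By the Lebesgue density theorem, for a fine enough partition the remaining boxes have total volume at most $|(u\triangle u')\cap\Omega|+\kappa$. Let $\kappa\to0$ slowly with $N$. ∎

**Proof of Lemma 4.2.** Let $\bar g$ be the conditional mean of $g$ given the sites that have a coordinate in $\lfloor\theta N\rfloor\mathbb Z$. Given these sites, the boxes between them are independent. For small $\theta$, (F4) and tensorization give
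$$2\,\omega^a((g-\bar g)^2)\le e^{\delta S/4}\mathcal G(g).$$
There are $O(S)$ conditioned sites. By (F1), each of their configurations has probability at least $2e^{-AS}$, for a suitable $A$. Thus $2\bar g^2\le e^{AS}\omega^a(g^2)$ everywhere. Integrate $g^2\le2(g-\bar g)^2+2\bar g^2$ over $\mathcal X$. ∎

## 5 Supercritical growth

### 5.1 Growth without a barrier

After nucleation we have no control over the shape of the liquid, so we need chains starting from very general sets. Put $\Gamma_1=(d+1)\Gamma/(d+3)$, and fix $R$ with $E_{1/2}([0,R]^d)<0$. A set $A$ is a *seed* if
$$|A|\ge v_c,\qquad E(A)\le\max(\Gamma_1,c_1|A|).$$
The constant $c_1\in(0,1/(2d)]$ depends only on $\sigma$ and $d$, and is fixed in the next proof.

**Lemma 5.1.** For every $M_1$ there is $a_0<1$ such that the following holds for all large $M$. Let $u\subset Q_M$ have finite perimeter, and suppose that $|A\setminus u|\le1/(2M)$, where $A$ is either a seed in $Q_{M_1}$ or a cube of side $R$ in $Q_{M/4+1}$. Then there is a chain from $u$ along which $E_{a_0}$ is nonincreasing and whose last set contains $Q_{M/4}$.

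**Proof.** Let $\Gamma_2=(\Gamma+\Gamma_1)/2$. Choose $a=a_0\in[1-c_1,1)$ with $a\Gamma>\Gamma_2$ and $(1-a)|Q_{M_1}|\le\Gamma_2-\Gamma_1$.

Starting from $u_0=u$, let $u_i$ minimize $E_a$ among the sets obtained by adding to $u_{i-1}$ a subset of $Q_{M-2}$ of volume at most $1/M$. Minimality gives (3.3) and shows that $E_a$ does not increase. Stop after the first step that adds volume at most $1/(2M)$, and call the last set $u^*$.

Adding a further volume of at most $1/(2M)$ to $u^*$ gives a competitor for the last step, so it cannot lower $E_a$. By submodularity,
$$w\subset Q_{M-2},\quad|w\setminus u^*|\le\tfrac1{2M}\quad\Longrightarrow\quad E_a(w\cap u^*)\le E_a(w).\tag{5.1}$$

We first show that $u^*\cap Q_{M/4+1}$ has a subset on which $E_a$ is negative.

**Case I: $A$ is a cube of side $R$.** Apply (5.1) to $A$.

**Case II: $A$ is a seed with $E(A)\le\Gamma_1$.** By the Wulff inequality, there is $\kappa>0$ such that no set with $E_a\le\Gamma_2$ has volume in $[v_c-\kappa,v_c+\kappa]$. Take $M>1/\kappa$. Take $s>0$ so small that $|(1+s)u^*\setminus u^*|\le1/(2M)$, and put
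$$w_0=A\cap u^*,\qquad w_{j+1}=\big((1+s)w_j\big)\cap u^*.$$
By (5.1), $E_a(w_0)\le\Gamma_2$, and hence $|w_0|>v_c$. Suppose that $|w_j|>v_c$ and $0\le E_a(w_j)\le\Gamma_2$. Then (5.1) and $v_c=(d-1)\Gamma$ give
$$E_a(w_{j+1})\le(1+s)^{d-1}\big(E_a(w_j)-asv_c\big)\le E_a(w_j)-c's$$
for small $s$, where $c'=(d-1)(a\Gamma-\Gamma_2)/2$. A step loses volume at most $1/(2M)$, so it cannot cross the forbidden interval, and $|w_{j+1}|>v_c$.

The energy therefore becomes negative within $1+\Gamma/(c's)$ steps. The total dilation is bounded independently of $s$ and $M$. For large $M$, all these sets lie in $Q_{M/4}$.

**Case III: $A$ is a seed with $E(A)\le c_1|A|$.** Put $w_0=A\cap u^*$ and $X_0=\{0\}$. Then $E_a(w_0)\le2c_1|A|$ and $|w_0|\ge|A|/2$. Given a set $w_j$ and a finite set $X_j$ with $w_j+X_j\subset u^*$, a step in direction $i$ is
$$X_{j+1}=X_j\cup(X_j+se_i),\qquad w_{j+1}=\{y\in w_j:y+X_{j+1}\subset u^*\}.$$
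Since $w_{j+1}\supset w_j\cap(w_j-se_i)$, the step removes volume at most $CsP(w_j)$. This is less than $1/(2M)$ for small $s$. The set $w_{j+1}$ is obtained from $w_j$ by finitely many intersections with translates of $u^*$. Applying a translate of (5.1) to each intersection gives $E_a(w_{j+1})\le E_a(w_j)$.

By induction, $P(w_j)\le|w_j|+2c_1|A|$, and so
$$|w_{j+1}|+2c_1|A|\ge(1-Cs)\big(|w_j|+2c_1|A|\big).$$
Let $R/s$ be an integer, and take $R/s$ steps in each direction. Fix $c_1\le e^{-2CdR}/6$. We obtain a set $w$ with
$$|w|\ge c_1|A|,\qquad w+\big(s\mathbb Z^d\cap[0,R]^d\big)\subset u^*.$$
By Fubini's theorem,
$$\int_w\big|(y+[0,R]^d)\setminus u^*\big|\,dy\le R^d\sup_{|z|_\infty\le s}|(u^*+z)\setminus u^*|,$$
and the right-hand side tends to zero with $s$. So some cube of side $R$ in $Q_{M_1+R}$ has volume at most $1/(2M)$ outside $u^*$. Apply (5.1) to that cube.

**Conclusion.** Among the minimizers of $E_a$ over subsets of $u^*\cap Q_{M/4+1}$, choose one of least volume and call it $w$. It has positive volume, and every proper subset of $w$ has strictly larger energy.

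If $w+y\subset u^*$ and $y'$ is close enough to $y$, then (5.1) applied to $w+y'$ forces $w+y'\subset u^*$. The required closeness does not depend on $y$. Hence $w+y\subset u^*$ for every $y\in Q_{M/2+1}$. By Fubini's theorem, $Q_{M/4}\subset u^*$. ∎

### 5.2 Proof of Theorem 2.3

Part (i) follows from Theorem 2.1 and Lemma 3.5(ii), applied to $\bar\eta_t$. We prove (ii).

**Step 1: sets without seeds.** Suppose that a bounded set $u$ contains no integer translate of a seed in $Q_{M_1}$. Cut $u$ into pieces $u^{(k)}$ along a grid of mesh $M_1$. Averaging over shifts of the grid, we can arrange that
$$\sum_kE(u^{(k)})\le E(u)+C|u|/M_1.$$
No piece is a seed. So each piece either has volume less than $v_c$ and energy at least $\Gamma|u^{(k)}|/v_c$, or has energy greater than $\max(\Gamma_1,c_1|u^{(k)}|)$. The sum is therefore at least $c_1|u|$, and it is at least $\Gamma_1$ if $|u|\ge v_c$.

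Fix $\Gamma_0\in(d\Gamma/(d+3),\Gamma_1)$. We can then fix an integer $M_1$ such that all these sets satisfy
$$E(u)\ge c_1|u|/2,\qquad E(u)\ge\Gamma_0\ \text{ if }|u|\ge v_c.\tag{5.2}$$
Take $a_0$ from Lemma 5.1, and put
$$a_1=\frac{1+a_0}2,\qquad\gamma_0=\frac{1-a_1}2,\qquad v_*=\frac{3\Gamma}{a_1-a_0}.$$
None of these depends on $\delta$. Now fix a large multiple $M$ of $4$, with $M\ge M(\delta/2)$.

**Step 2: counting seeds.** The seeds in $Q_{M_1}$ form a compact family in $L^1$. Choose $q$ and finitely many unions of cells $A_j\subset Q_{M_1}$ such that every seed in $Q_{M_1}$ is within $1/(8M)$ of some $A_j$ in $L^1$, and conversely. Put $v_j=|A_j|-1/(4M)$.

Call $x\in\mathbb T$ *hot* if one of the constraints $(A_j,v_j)$ fails at $x$, and let $K(\eta)$ be the number of hot sites. A set admissible for this list contains no integer translate of a seed in $Q_{M_1}$, so it satisfies (5.2). By Proposition 3.1 and a union bound over windows,
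$$\mu(\mathcal R^c\mid K=0)\le e^{(\Theta-\Gamma_0+o(1))S}\to0.\tag{5.3}$$
In particular $\mu(K=0)\le2\mu(\mathcal R)$. Clearing the cells of $x+Q_{M_1}$ for every hot $x$ leaves no hot site. By (F3),
$$\mu(K=k)\le|\mathbb T|^ke^{CkS}\mu(K=0)\le e^{C_1kS}\mu(\mathcal R),\qquad k\ge1.\tag{5.4}$$

**Step 3: seeds force dissipation.** Call $x$ *full* if $\int_{x+Q_{M/4}}\varphi_\eta\ge|Q_{M/4}|-v_*$. Call $x$ *active* if it is not full and is either hot or adjacent to a full site.

Let $\mathcal F\subset\mathcal K_M$ be the closed set of profiles that satisfy $\int_{Q_{M/4}}\varphi\le|Q_{M/4}|-v_*$ and at least one of the conditions
$$\sum_{c\subset A_j}\Big[\int_c\varphi\Big]_+\ge v_j\ \text{ for some }j,\qquad\int_{Q_{M/4}\pm e_i}\varphi\ge|Q_{M/4}|-v_*\ \text{ for some }\pm e_i.$$
The profile around an active site is within $o(1)$ of $\mathcal F$.

Every set $u\in\mathcal F$ of finite perimeter satisfies the hypothesis of Lemma 5.1. Under the first condition, $u$ misses at most volume $3/(8M)$ of a seed. Under the second, it misses at most volume $v_*\lfloor M/(2R)\rfloor^{-d}\le1/(2M)$ of some cube of side $R$. The chain given by the lemma adds volume at least $v_*$ without increasing $E_{a_0}$. It is therefore an $(a_1,0)$-chain, and Proposition 3.4 applies with $b=0$.

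Since $M_0^d\ge2v_c$, configurations in $\mathcal R$ have at most $|\Lambda|/2$ particles, and the dynamics preserves this. For such configurations $\varphi_\eta$ has average at most $1/2$, so the fraction of full sites is bounded away from one. By the isoperimetric inequality on the torus, the number of non-full sites adjacent to a full site is at least $c/L$ times the number of full sites. Every hot site is active or full. Hence the number of active sites is at least $cK/L$.

Let
$$\mathcal V=\{\Lambda\text{ regular},\ \varepsilon_\Lambda\ge(1-\gamma_0)\varepsilon,\ |\eta|\le|\Lambda|/2\}.$$
Proposition 3.4, with the whole torus as reservoir, gives
$$\mu(g^2K\mathbf 1_{\mathcal V})\le CL^3e^{\delta S/2}\mathcal D(g)+CL|\Lambda|e^{-2\Gamma S}\mu(g^2).\tag{5.5}$$

**Step 4: a bound on the total dissipation.** Let $f_t=e^{t\mathcal L}\mathbf 1_{\mathcal R}\in[0,1]$, so that the law of $\eta_t$ is $f_t\mu/\mu(\mathcal R)$. For $t>0$, on each set of configurations with a given number of particles, $f_t$ is either positive or identically zero. For $r\in(0,1]$ define
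$$h(r)=1+\log\frac1r,\qquad G(r)=\sqrt{r/h(r)},\qquad\Psi(r)=-\int_0^r\log h(r')\,dr',$$
with $G(0)=\Psi(0)=0$. Direct computation gives
$$G'(r)^2\le\frac1{rh(r)}=\Psi''(r),\qquad0\le-\Psi(r)\le r\big(1+\log h(r)\big).$$
By Cauchy–Schwarz, $(G(r)-G(r'))^2\le(r-r')(\Psi'(r)-\Psi'(r'))$. Hence $\mathcal D(G(f_t))\le-\frac d{dt}\mu(\Psi(f_t))$.

Jensen's inequality and (3.1) give $\mathbb E\,h(f_T(\eta_T))\le1+\log(1/\mu(\mathcal R))\le C|\Lambda|$. Integrating in time and using Jensen's inequality again,
$$\int_0^T\mathcal D(G(f_t))\,dt\le\mu(\mathcal R)\big(1+\log(C|\Lambda|)\big)\le CS\mu(\mathcal R).\tag{5.6}$$

**Step 5: conclusion.** By (5.4), uniformly in $t$,
$$\mathbb P\big(K(\eta_t)\ge1,\ h(f_t(\eta_t))>(C_1+1)SK(\eta_t)\big)\le\sum_{k\ge1}e^{1-kS}\to0.$$
On the rest of $\{K\ge1\}$ we have $f_t\le CSK\,G(f_t)^2$. Also, (5.3) and $f_t\le1$ give $\mathbb P(K(\eta_t)=0)\le\mathbb P(\eta_t\in\mathcal R)+o(1)$. Therefore
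$$\mathbb P(\eta_t\in\mathcal V)\le\mathbb P(\eta_t\in\mathcal R)+\frac{CS}{\mu(\mathcal R)}\,\mu\big(G(f_t)^2K\mathbf 1_{\mathcal V}\big)+o(1).$$

Average over $t\in[0,T]$. The first term tends to zero by (2.2), applied with $\delta/2$. By (5.5), (5.6) and $\mu(G(f_t)^2)\le\mu(\mathcal R)$, the second is at most
$$CS^2L^3e^{\delta S/2}\,T^{-1}+CSL|\Lambda|e^{-2\Gamma S}.$$
The assumption $\Theta\le d\Gamma/(d+3)$ gives $L^3\le e^{(\Gamma-\Theta+o(1))S}$, so both terms tend to zero. Lemma 3.5(i) removes the regularity condition from $\mathcal V$, and the bound on the number of particles holds almost surely. ∎

## Appendix: Proof of Lemma 3.2

Put $\lambda=d/(d-1)$, and let $A$ minimize $E_\lambda$ among the subsets of the admissible set $u$. It suffices to show that $E_\lambda(A)\ge0$.

For $y$ in the essential support of $A$, let $V(r)=|A\cap(y+Q_r)|$. For almost every $r$, cutting $A$ along the boundary of $y+Q_r$ adds at most $CV'(r)$ to the total surface energy. Comparing $A$ with $A\setminus(y+Q_r)$ gives
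$$E_\lambda\big(A\cap(y+Q_r)\big)\le CV'(r).$$
By the Wulff inequality, $V'\ge cV^{1-1/d}$ as long as $V\le v_c/2$. Hence $V(1)\ge c_2$, for a constant $c_2>0$ independent of $M_0$.

Join two points of the support when their sup-norm distance is at most $1$, and consider the resulting connected classes. Suppose that the class of $y$ leaves $y+Q_{M_0/4}$. Then this cube contains at least $cM_0$ points of the support at mutual distances greater than $2$. The translates of $Q_1$ centred at these points are disjoint and lie in a single window. This gives $cc_2M_0\le v_c$, which is false for large $M_0$.

So each class lies in a window. It therefore has volume at most $v_c$, and nonnegative $E_\lambda$ by the Wulff inequality. Distinct classes are at distance at least $1$, so their energies add. Thus $E_\lambda(u)\ge E_\lambda(A)\ge0$. ∎
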